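# Optimal Designs and the Sharp Proportional Dvoretzky–Rogers Factorization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the dependence on $\varepsilon$ in the proportional Dvoretzky–Rogers factorization of Bourgain and Szarek. Every $n$-dimensional real normed space contains $k\ge(1-\varepsilon)n$ vectors with $\max_j|a_j|\le\|\sum_j a_ju_j\|\le C\varepsilon^{-1/2}(\sum_j a_j^2)^{1/2}$, and the order $\varepsilon^{-1/2}$ is optimal. For convex bodies without symmetry, the optimal order is $\varepsilon^{-1}$. The previous upper bounds were $\varepsilon^{-1}$ and $\varepsilon^{-3}$. The factorization is built from the Christoffel polynomials of a sequence of regularized $D$-optimal designs, and Gaussian polytopes give the matching lower bounds. We also obtain the sharp distance to the cube for subspaces of proportional dimension.

## 1. Introduction

### 1.1. Proportional factorization

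Write $B_p^k$ for the unit ball of $\ell_p^k$. For a convex body $K\subset\mathbb R^n$, an integer $1\le k\le n$ and $p\in\{1,2\}$, set
$$
R_p(K,k):=\inf\{R:\ B_1^k\subset T(K)\subset R\,B_p^k\ \text{ for some affine }T:\mathbb R^n\to\mathbb R^k\}.
$$
The Cauchy–Schwarz inequality gives
$$
R_1(K,k)\le\sqrt k\,R_2(K,k).\tag{1}
$$

If $K=-K$, one may replace $T$ by its linear part. Let $X$ be the normed space whose dual unit ball is $K$. Passing to support functions, $R_2(K,k)$ is the least $R$ for which some $u_1,\dots,u_k\in X$ satisfy
$$
\max_j|a_j|\le\Big\|\sum_j a_ju_j\Big\|_X\le R\Big(\sum_j a_j^2\Big)^{1/2}\qquad\text{for all }a\in\mathbb R^k.
$$
Equivalently, it is the constant of factorization of the identity $\ell_2^k\to\ell_\infty^k$ through $X$. Likewise, $R_1(K,k)$ is the least Banach–Mazur distance from a $k$-dimensional subspace of $X$ to $\ell_\infty^k$.

For $0<\varepsilon\le1/2$, let $c_{\rm sym}(\varepsilon)$ be the supremum of $R_2(K,\lceil(1-\varepsilon)n\rceil)$ over all $n$ and all symmetric bodies $K\subset\mathbb R^n$. Let $c_{\rm gen}(\varepsilon)$ be the supremum over all convex bodies.

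Bourgain and Szarek [1] proved that $c_{\rm sym}(\varepsilon)$ is finite. Szarek and Talagrand [17] obtained the bound $C\varepsilon^{-2}$, and Giannopoulos [8, 9] reached $C\varepsilon^{-1}$. Szarek [16] proved the lower bound $c\,\varepsilon^{-1/10}$. The nonsymmetric question was introduced by Litvak and Tomczak-Jaegermann [13], whose loss $\varepsilon^{-4}$ was reduced to $\varepsilon^{-3}$ by Youssef [20]. Finding the correct dependence on $\varepsilon$ is recorded as an open problem in [20, Section 3].

### 1.2. Contribution

This paper solves both versions of the problem. Up to universal constant factors,
$$
c_{\rm sym}(\varepsilon)\asymp\varepsilon^{-1/2},\qquad c_{\rm gen}(\varepsilon)\asymp\varepsilon^{-1}.\tag{2}
$$
The upper bounds are given by Theorem 5 and hold in every dimension. The lower bounds are given by Theorem 6, in the stronger form of estimates for $R_1$.

The method comes from the approach to optimal design of De Castro, Gamboa, Henrion, Hess and Lasserre [4]. They maximize a concave criterion over a set of moments. The optimality conditions then yield a Christoffel polynomial that is bounded on the whole design space, in line with the equivalence theorem of Kiefer and Wolfowitz [11].

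We take $K$ as the design space and regularize the $D$-criterion. The Christoffel polynomial then certifies that $K$ lies close to a subspace of small dimension. In suitable coordinates this certificate exists for *every* weighting of the coordinates. We can therefore thin out the coordinates gradually and solve a new design problem after each step, as in Algorithm 1.

> **Algorithm 1: Factorization through a convex body**
>
> 1. Choose $n$ points of $K$ with maximal absolute determinant and use them as a basis.
> 2. Give each coordinate weight one. Solve the design problem (4) to obtain an approximating subspace $V$.
> 3. Solve (4) for the current weights at a finer scale. Remove a quarter of the remaining coordinates while nearly preserving the weighted norm on $V$ plus the new subspace.
> 4. Repeat Step 3 until few coordinates remain.
> 5. Fit an element of $V$ to these coordinates by least squares, and return the residual on the removed coordinates.

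Several ingredients are borrowed.

- Repeated thinning by the theorem of Marcus, Spielman and Srivastava [14] goes back to Nitzan, Olevskii and Ulanovskii [15]. Its combination with least squares is familiar from sampling recovery [5, 18].
- Dividing out block sums in the nonsymmetric case is the device of [13].
- The lower bounds use Gluskin's polytopes [10], Szarek's estimate for small singular values [16], and a sparse discretization in the spirit of Tikhomirov [19]. Summing the Euclidean lengths of dual vectors is an idea used by Friedland [6].

The closest recent work concerns the endpoint $k=n$. Friedland, Naor and Youssef [7] proved $R_1(K,n)\le Cn^{2/3}$ for symmetric $K$, also by way of a determinant objective. Lower bounds at this endpoint are given in [6, 19]. Taking $n\approx1/\varepsilon$ in (1) turns these into lower bounds for $c_{\rm sym}$, but by [7] that route cannot go beyond $\varepsilon^{-1/6}$.

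### 1.3. Outline of the paper

Section 2 fixes coordinates and bounds determinants of moment matrices. Section 3 treats the regularized design problem. Section 4 recovers the factorization from its solutions, and Section 5 proves optimality. Two examples and a conclusion follow. The random matrix estimates are proved in Appendix A.

## 2. Saturated designs and moments

### 2.1. Notation

We write $|x|$ for the Euclidean norm, $\|A\|$ for the operator norm and $\|A\|_{\rm HS}$ for the Hilbert–Schmidt norm. We put $[n]=\{1,\dots,n\}$ and $\mathbf 1=(1,\dots,1)$. The letters $c,C$ denote positive universal constants that may change from line to line. Throughout, $d:=n-k$.

A *weight* is a vector $w\in[0,\infty)^n$. We associate with it
$$
|w|_1=\sum_j w_j,\qquad D_w=\operatorname{diag}(\sqrt{w_j}),\qquad \|x\|_w=|D_wx|.
$$

### 2.2. Saturated designs

Let $\mathcal X\subset\mathbb R^n$ be a compact set that spans $\mathbb R^n$. A *saturated $D$-optimal design* is an $n$-tuple of points of $\mathcal X$ with maximal absolute determinant. We call $\mathcal X$ *normalized* if the standard basis $(e_1,\dots,e_n)$ is such a design. This can always be arranged by a linear change of variables.

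If $\mathcal X$ is normalized, $S\subset[n]$ has $t$ elements and $x^1,\dots,x^t\in\mathcal X$, then
$$
\big|\det(x^i_j)_{j\in S,\ i\le t}\big|\le1.\tag{3}
$$
Indeed, up to sign this is the determinant obtained from $(e_1,\dots,e_n)$ on replacing the $e_j$, $j\in S$, by $x^1,\dots,x^t$.

### 2.3. Moment matrices

An *approximate design* is a finitely supported probability measure $\nu=\sum_i\nu_i\delta_{x^i}$ on $\mathcal X$. Its weighted moment matrix is
$$
M_w(\nu)=\sum_i\nu_i\,(D_wx^i)(D_wx^i)^\top .
$$
These matrices form a convex set $\mathcal M_w$, which is compact by Carathéodory's theorem.

**Lemma 1.** *If $\mathcal X$ is normalized, $M\in\mathcal M_w$ and $\rho>0$, then*
$$
\log\det(I+\rho M)\le2\sqrt{\rho|w|_1}.
$$

*Proof.* Write $M=M_w(\nu)$. By the Cauchy–Binet formula and (3), the principal minor of $M$ indexed by a set $S$ of size $t$ is at most
$$
\prod_{j\in S}w_j\sum_{i_1<\dots<i_t}\nu_{i_1}\cdots\nu_{i_t}\le\frac1{t!}\prod_{j\in S}w_j .
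$$
Expanding in principal minors gives
$$
\det(I+\rho M)\le\sum_{t\ge0}\frac{(\rho|w|_1)^t}{(t!)^2}\le\Big(\sum_{t\ge0}\frac{(\rho|w|_1)^{t/2}}{t!}\Big)^2=e^{2\sqrt{\rho|w|_1}}.\qquad\square
$$

## 3. The regularized problem on moments

Fix a weight $w\neq0$ and a real number $\ell>0$. Put $\rho=\ell^2/|w|_1$ and consider
$$
\max\ \log\det(I+\rho M)\qquad\text{s.t. }M\in\mathcal M_w.\tag{4}
$$
This is a Bayesian $D$-optimal design problem [2]. It has a solution $M^\star$ by compactness. Its *Christoffel polynomial* is
$$
p^\star(x)=(D_wx)^\top(I+\rho M^\star)^{-1}(D_wx).
$$

**Theorem 2 (Christoffel certificate).** *Let $\mathcal X$ be normalized. Then,*

a) *For every $x\in\mathcal X$,*
$$
\rho\,p^\star(x)\le\operatorname{tr}\big(\rho M^\star(I+\rho M^\star)^{-1}\big)\le2\ell .
$$

b) *There is a subspace $V(w,\ell)\subset\mathbb R^n$ of dimension at most $4\ell$ such that*
$$
\min_{v\in V(w,\ell)}\|x-v\|_w^2\le\frac{4|w|_1}{\ell}\qquad\text{for all }x\in\mathcal X.\tag{5}
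$$

*Proof.* a) The segment from $M^\star$ to $(D_wx)(D_wx)^\top$ is feasible. The derivative of the objective along it is therefore nonpositive at $M^\star$, which is the first inequality. For the second, apply $\lambda/(1+\lambda)\le\log(1+\lambda)$ to the eigenvalues of $\rho M^\star$ and use Lemma 1.

b) Let $V'$ be spanned by the eigenvectors of $\rho M^\star$ with eigenvalue at least $1$. Each contributes at least $1/2$ to the trace in a), so $\dim V'\le4\ell$. On $(V')^\perp$ the eigenvalues of $(I+\rho M^\star)^{-1}$ are at least $1/2$. Hence
$$
\operatorname{dist}(D_wx,V')^2\le2p^\star(x)\le4\ell/\rho=4|w|_1/\ell .
$$
Finally, $V'$ lies in the range of $D_w$. Thus $V'=D_wV(w,\ell)$ for a subspace $V(w,\ell)$ of the same dimension. $\square$

**Remark 1 (The critical rate).** Inequality (5) says that the Kolmogorov widths of $\mathcal X$ decay like $\ell^{-1/2}$. This is just too slow for the square summability required in sampling theorems such as [5]. The next section compensates by using (5) for a whole sequence of weights.

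## 4. Recovering the factorization

### 4.1. Thinning a weight

We use the following case of [14, Corollary 1.5]. *If finitely many vectors satisfy $\sum_i u_iu_i^\top=I$ and $|u_i|^2\le\delta$, then they can be split into two classes, each of which satisfies $\|\sum u_iu_i^\top\|\le(2^{-1/2}+\delta^{1/2})^2$.*

**Lemma 3.** *Let $w$ be a weight with $m\ge1$ nonzero entries, and let $U\subset\mathbb R^n$ be a subspace of dimension at most $q$, where $q>0$. Put $\delta=2q/m$ and $\eta=2\sqrt{2\delta}+2\delta$. There is a weight $w'\le2w$, with at most $3m/4$ nonzero entries, such that*
$$
(1-\eta)\|f\|_w^2\le\|f\|_{w'}^2\le(1+\eta)\|f\|_w^2\qquad\text{for all }f\in U.
$$

*Proof.* If $D_wU=\{0\}$, take $w'=0$. Otherwise, form a matrix whose columns are an orthonormal basis of $D_wU$. Let $u_j$, $j\in\operatorname{supp}w$, be its rows. Then $\sum_j u_ju_j^\top=I$ and $\sum_j|u_j|^2\le q$. So at least $m/2$ indices are *light*, meaning that $|u_j|^2\le\delta$.

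Replace every other $u_j$ by $b$ copies of $u_j/\sqrt b$, with $b$ so large that these have squared norm at most $\delta$. Split the resulting family by the theorem just quoted. Twice the sum of $uu^\top$ over either class is at most $(1+\eta)I$. As these two matrices add up to $2I$, each is also at least $(1-\eta)I$.

Choose a class containing at most half of the light vectors. Let $w'_j$ be $2w_j$ times the proportion of the copies of $u_j$ that lie in this class. At least $m/4$ light indices receive weight zero, and the matrix inequalities above are the required bounds. $\square$

### 4.2. The least squares residual

Set $C_0=400^4$.

**Proposition 4.** *Let $\mathcal X$ be normalized and let $r\ge1$. Let $Z\subset\mathbb R^n$ be a subspace of dimension at most $r$ that contains $\mathbf 1$. There are a set $\sigma\subset[n]$ with $|\sigma|\le C_0r$ and a linear map $T:\mathbb R^n\to\mathbb R^n$ such that*
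$$
Te_j=e_j\ \ (j\notin\sigma),\qquad T(Z)=\{0\},\qquad |Tx|\le7\sqrt{n/r}\ \ (x\in\mathcal X).
$$

*Proof.* Put $V=Z+V(\mathbf 1,r)$, so that $\dim V\le5r$.

*The weights.* Start from $w^0=\mathbf 1$, and let $m_t$ be the number of nonzero entries of $w^t$. As long as $m_t>C_0r$, put
$$
\ell_t=\sqrt{rm_t},\qquad \theta_t=(r/m_t)^{1/4},\qquad U_t=V+V(w^t,\ell_t).
$$
Obtain $w^{t+1}$ by applying Lemma 3 to $w^t$ and $U_t$ with $q=9\ell_t$. Here $\delta=18\theta_t^2$ and $\theta_t\le1/400$, so the distortion is
$$
\eta_t=12\theta_t+36\theta_t^2\le13\theta_t.
$$
Since $m_{t+1}\le3m_t/4$, the process stops at some $N\ge0$, and
$$
\sum_{t<N}\theta_t\le\frac1{400}\cdot\frac1{1-(3/4)^{1/4}}\le\frac{15}{400},\qquad\sum_{t<N}\eta_t\le\frac12 .
$$
Consequently $\prod(1-\eta_t)\ge1/2$ and $\prod(1+\eta_t)\le2$. Every $U_t$ contains $V$, so
$$
\tfrac12|v|^2\le\|v\|_{w^t}^2\le2|v|^2\qquad(v\in V,\ 0\le t\le N).\tag{6}
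$$
Taking $v=\mathbf 1$ gives $|w^t|_1\le2n$.

*The residuals.* Fix $x\in\mathcal X$ and let $y$ be its Euclidean projection onto $V^\perp$. By (5), $|y|\le2\sqrt{n/r}$.

For $t<N$, let $f$ be a best approximation to $y$ from $U_t$ in the seminorm $\|\cdot\|_{w^t}$. Then $\|f\|_{w^t}\le\|y\|_{w^t}$. Since $x-y\in U_t$, inequality (5) also gives
$$
\|y-f\|_{w^t}^2\le8n/\ell_t=8\theta_t^2\,n/r .
$$
We estimate $f$ by Lemma 3, and $y-f$ by the inequality $w^{t+1}\le2w^t$. This yields
$$
\|y\|_{w^{t+1}}\le\sqrt{1+\eta_t}\,\|y\|_{w^t}+4\theta_t\sqrt{n/r}.
$$
Iterating,
$$
\|y\|_{w^N}\le\sqrt2\,\Big(2+4\sum_{t<N}\theta_t\Big)\sqrt{n/r}\le2.15\sqrt{2n/r}.\tag{7}
$$

*The operator.* Let $\sigma=\operatorname{supp}w^N$. By (6), $\|\cdot\|_{w^N}$ is a norm on $V$. Every $z\in\mathbb R^n$ therefore has a unique best approximation $Lz\in V$ in this seminorm. The map $L$ is linear, fixes $V$, and vanishes on $e_j$ for $j\notin\sigma$. So $T=I-L$ has the first two properties.

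For $x$ and $y$ as above, $Tx=y-Ly$. By (6) and (7),
$$
|Ly|\le\sqrt2\,\|Ly\|_{w^N}\le\sqrt2\,\|y\|_{w^N}\le4.3\sqrt{n/r}.
$$
Hence $|Tx|\le7\sqrt{n/r}$. $\square$

### 4.3. The upper bounds

**Theorem 5 (Factorization).** *Let $1\le k\le n$ and $d=n-k$. Then,*

a) *If $\mathcal X\subset\mathbb R^n$ is normalized, there are a set $J\subset[n]$ of size $k$ and a linear map $T_J:\mathbb R^n\to\mathbb R^J$ such that $T_Je_j=e_j$ for $j\in J$ and $|T_Jx|\le C\sqrt{n/(d+1)}$ on $\mathcal X$. In particular, every symmetric convex body $K\subset\mathbb R^n$ satisfies*
$$
R_2(K,k)\le C\sqrt{\frac n{d+1}} .
$$

b) *Every convex body $K\subset\mathbb R^n$ satisfies*
$$
R_2(K,k)\le C\,\frac n{d+1}.
$$

*Proof.* Write $P_J$ for the coordinate projection onto $\mathbb R^J$.

a) By (3), $\mathcal X\subset[-1,1]^n$. If $d<C_0$, any $J$ of size $k$ works with $T_J=P_J$. Otherwise apply Proposition 4 with $r=d/C_0$ and $Z=\mathbb R\mathbf 1$. Choose $J\subset[n]\setminus\sigma$ of size $k$ and put $T_J=P_JT$.

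For the last assertion, normalize $K$ and take $\mathcal X=K$. Then $T_J(K)$ is convex and contains $\pm e_j$ for all $j\in J$.

b) By John's theorem, an affine image of $K$ lies between $B_2^n$ and $nB_2^n$. Thus $R_2(K,k)\le n$, which settles the case $d<2C_0$.

Suppose now that $d\ge2C_0$, and put $r=\lfloor d/(2C_0)\rfloor$. Normalize $K$. Partition $[n]$ into $r$ nonempty blocks of size at most $2n/r$, and let $Z$ be spanned by their indicator vectors $\mathbf 1_B$. Take $\sigma$ and $T$ from Proposition 4.

Call a block $B$ *good* if $|B\setminus\sigma|\ge|B|/2$. Let $J$ be the union of the sets $B\setminus\sigma$ over the good blocks. Every block has at most $2|B\cap\sigma|$ elements outside $J$, so $|J|\ge n-2|\sigma|\ge k$. Put $T_J=P_JT$ and $K'=T_J(K)$. Then $0\in K'$, because $\mathbf 1_B/|B|\in K\cap Z$.

Let $B$ be good, and let $h\in[-1,1]^n$ be supported on $B\setminus\sigma$. Since $T_J(\mathbf 1_B+h)=h$, we have
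$$
\frac h{2|B|}=\sum_{j\in B}\frac{1+h_j}{2|B|}\,T_Je_j .
$$
The coefficients are nonnegative and sum to at most $1$. Hence $h/(2|B|)\in K'$.

Put $b=|B\setminus\sigma|$. The discrete cosine basis of $\mathbb R^{B\setminus\sigma}$ is orthonormal, and its entries have absolute value at most $\sqrt{2/b}$. For each of its vectors $f$, we may take $h=\pm\sqrt{b/2}\,f$ above. Moreover,
$$
\frac{\sqrt{b/2}}{2|B|}\ge\frac1{4\sqrt{|B|}}\ge\lambda:=\frac14\sqrt{\frac r{2n}} .
$$
So $K'$ contains $\pm\lambda f$ for all vectors $f$ of an orthonormal basis of $\mathbb R^J$. It is contained in the ball of radius $7\sqrt{n/r}$. Projecting onto $k$ of these basis vectors and dividing by $\lambda$ gives
$$
R_2(K,k)\le40\,n/r\le160\,C_0\,n/d.\qquad\square
$$

## 5. Optimality

**Theorem 6 (Lower bounds).** *There is a universal constant $C_1$ with the following property. Let $n\ge2$, and suppose that $d=n-k$ satisfies*
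$$
C_1n^{5/6}(\log n)^{1/6}\le d\le n/2.\tag{8}
$$
*Then,*

a) *Some symmetric convex body $K\subset\mathbb R^n$ satisfies $R_1(K,k)\ge c\,n/\sqrt d$.*

b) *Some convex body $K\subset\mathbb R^n$ satisfies $R_1(K,k)\ge c\,n^{3/2}/d$.*

For fixed $\varepsilon$ and $k=\lceil(1-\varepsilon)n\rceil$, we have $d\le\varepsilon n<d+1$, and (8) holds for large $n$. Theorems 5 and 6, together with (1), therefore prove (2).

### 5.1. A generic matrix

If $d>n/24$, the Euclidean ball proves both parts of Theorem 6, since $R_1(B_2^n,k)=\sqrt k$. From now on we assume $d\le n/24$ and set
$$
m=800n,\qquad s=\lceil(n/d)^4\rceil,\qquad q=\lceil n/8\rceil .
$$
Let $\mathcal H$ be the set of $m\times k$ matrices whose entries lie in $s^{-1}\mathbb Z$ and have absolute values summing to at most $2n$. For $H\in\mathcal H$, let $\kappa(H)$ be the $q$-th smallest of its $k$ singular values.

Suppose that the absolute values of the entries of a real $m\times k$ matrix $H$ sum to at most $2n$. Rounding each entry toward zero gives a matrix $H'\in\mathcal H$ with
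$$
\|H-H'\|_{\rm HS}^2\le2n/s\le2d^4/n^3.\tag{9}
$$

**Lemma 7.** *If $C_1$ is large enough, there is an $n\times m$ matrix $\Gamma$, with columns $g_1,\dots,g_m$, such that:*

a) *$\|\Gamma\|\le150$.*

b) *$\sum_l|\langle g_l,v\rangle+z|\ge100\sqrt n\,|v|$ for all $v\in\mathbb R^n$ and $z\in\mathbb R$.*

c) *For every $H\in\mathcal H$ there is a $k\times d$ matrix $W$ with orthonormal columns such that $\|\Gamma HW\|\le C\kappa(H)\,d/n$.*

d) *Let $\Lambda\subset[m]$ with $|\Lambda|\le n/32$, and let $Q_\Lambda$ be the orthogonal projection onto $\{g_l:l\in\Lambda\}^\perp$. If $H\in\mathcal H$ satisfies $\|H\|\le6$ and its rows indexed by $\Lambda$ vanish, then*
$$
\|H\|_{\rm HS}\le2\|Q_\Lambda\Gamma H\|_{\rm HS}+14\sqrt d .
$$

*Proof.* See Appendix A. $\square$

### 5.2. Proof of Theorem 6

Take $K=\operatorname{conv}\{\pm g_l\}$ for part a), and $K=\operatorname{conv}\{g_l\}$ for part b). By Lemma 7b) the $g_l$ lie in no affine hyperplane, so both sets are convex bodies. Suppose that $T(x)=\alpha x+z$ satisfies $B_1^k\subset T(K)\subset RB_1^k$. We first derive an inequality common to both cases.

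Since $\pm e_i\in T(K)$, there are $m\times k$ matrices $A^\pm$, with columns in $B_1^m$, such that
$$
\alpha\Gamma A^\pm+z\mathbf 1^\top=\pm I_k.\tag{10}
$$
In case b) their columns can be taken to be probability vectors. The matrix $A=(A^+-A^-)/2$ satisfies $\alpha\Gamma A=I_k$.

Let $\alpha_1,\dots,\alpha_k$ be the rows of $\alpha$. By Lemma 7b),
$$
100\sqrt n\sum_i|\alpha_i|\le\sum_l\|T(g_l)\|_{\ell_1}\le800nR .
$$
With $\tau=32R/\sqrt n$, this reads $\sum_i|\alpha_i|\le\tau n/4$. Put
$$
\lambda_i=\max\{1,|\alpha_i|/\tau\},\qquad\Delta=\operatorname{diag}(\lambda_i),\qquad H=A\Delta,\qquad J=\{i:\lambda_i=1\}.
$$
Then $\sum_i\lambda_i\le2n$ and $|J|\ge k-n/4\ge n/2$. Moreover,
$$
\Delta^{-1}\alpha\,\Gamma H=I_k,\qquad\|\Delta^{-1}\alpha\|_{\rm HS}\le\tau\sqrt n=32R .
$$
Round $H$ to $H'\in\mathcal H$, and take $W$ from Lemma 7c) applied to $H'$. By Cauchy–Schwarz, Lemma 7a) and (9),
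$$
d=\operatorname{tr}(W^\top\Delta^{-1}\alpha\,\Gamma HW)\le32R\,\|\Gamma HW\|_{\rm HS}\le CR\,\frac{d^{3/2}}n\Big(\kappa(H')+\sqrt{d/n}\Big).\tag{11}
$$
It remains to bound $\kappa(H')$.

a) The columns of $H'$ indexed by $J$ have Euclidean norm at most $1$. The matrix they form thus has at most $n/4$ singular values greater than $2$. So $H'$ has norm at most $2$ on a subspace of dimension at least $n/4\ge q$. Hence $\kappa(H')\le2$, and (11) gives $R\ge cn/\sqrt d$.

b) Put $S=(A^++A^-)/2$. Its columns are probability vectors, and $|A_{li}|\le S_{li}$ for all $l,i$. By (10), $\alpha\Gamma S=-z\mathbf 1^\top$. Since $\dim\ker\alpha=d$, it follows that
$$
\operatorname{rank}\Gamma S\le d+1.
$$

Let $\Lambda$ index the rows of $S$ whose sum exceeds $32$, so that $|\Lambda|\le n/32$. Replace these rows by zero to get $S_0$, and round $S_0$ to $S_0'\in\mathcal H$. Both matrices are nonnegative, with column sums at most $1$ and row sums at most $32$. By Schur's test, their operator norms are at most $\sqrt{32}<6$.

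The matrix $Q_\Lambda\Gamma S_0=Q_\Lambda\Gamma S$ has rank at most $d+1$ and norm at most $900$. Its Hilbert–Schmidt norm is therefore at most $C\sqrt d$. By (9), $\|S_0-S_0'\|_{\rm HS}\le\sqrt{2d}$. Applying Lemma 7d) to $S_0'$, we conclude that
$$
\|S_0\|_{\rm HS}\le C\sqrt d .
$$

For $i\in J$ we have $|H'_{li}|\le S_{li}$. So the submatrix of $H'$ with rows outside $\Lambda$ and columns in $J$ has Hilbert–Schmidt norm at most $C\sqrt d$. It then has operator norm at most $C\sqrt{8d/n}$ on a subspace of $\mathbb R^J$ of codimension at most $n/8$. Intersect this subspace with the kernel of the rows of $H'$ indexed by $\Lambda$. The intersection has dimension at least $n/2-n/8-n/32\ge q$. Hence $\kappa(H')\le C\sqrt{d/n}$, and (11) gives $R\ge cn^{3/2}/d$. $\square$

## 6. Examples

### 6.1. Subspaces close to the cube

By Theorem 5a) and (1), every $n$-dimensional normed space has a subspace of dimension $k=\lceil(1-\varepsilon)n\rceil$ at Banach–Mazur distance at most $C\sqrt{n/\varepsilon}$ from $\ell_\infty^k$. The factorizations in [8, 20] give $C\sqrt n/\varepsilon$. By Theorem 6a), the new order is optimal in both parameters when $C(\log n/n)^{1/6}\le\varepsilon\le1/2$.

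### 6.2. Polynomial regression

Let $\Omega$ be a compact design space, and let $\mathbf F$ be a vector of $n$ polynomials that are linearly independent on $\Omega$. The saturated $D$-optimal designs of $\mathcal X=\mathbf F(\Omega)$ correspond to Fekete points $t_1,\dots,t_n\in\Omega$. For the sum of the squares of their Lagrange polynomials, (3) gives only the bound $n$.

Theorem 5a) provides a set $J$ of at least $(1-\varepsilon)n$ indices and polynomials $f_j$, $j\in J$, in the span of $\mathbf F$ such that
$$
f_j(t_i)=\delta_{ij}\quad(i,j\in J),\qquad\sum_{j\in J}f_j^2\le C/\varepsilon\quad\text{on }\Omega .
$$
The constant does not depend on $\Omega$, the degree or the number of variables.

## 7. Conclusion

The proportional Dvoretzky–Rogers constant has order $\varepsilon^{-1/2}$ for symmetric bodies and $\varepsilon^{-1}$ for general ones. The lower bounds proved here require the codimension to satisfy (8), which is enough to determine both constants. Some restriction on the codimension is necessary. For symmetric $K$, the result of [7] gives $R_1(K,k)\le R_1(K,n)\le Cn^{2/3}$, so Theorem 6a) fails when $d$ is much smaller than $n^{2/3}$. We have not determined the exact range of validity.

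## Appendix A. Proof of Lemma 7

Let the entries of $\Gamma$ be independent $N(0,1/n)$ variables. We show that each of the four properties fails with probability at most $1/5$.

Besides standard Gaussian inequalities [3, 12], we use the following estimate of Szarek [16, Theorem 1.2]. *Let $G$ be an $N\times N$ matrix with independent $N(0,1/N)$ entries, and let $1\le j\le N/2$. With probability at least $1-Ce^{-cj^2}$, the $j$ smallest singular values of $G$ are at most $Cj/N$.*

If $H\in\mathcal H$, then $sH$ is a sum of $2ns$ terms, each of which is zero or a signed matrix unit. By (8),
$$
\log|\mathcal H|\le2ns\log(2mk+1)\le C\,n^5d^{-4}\log n\le C\,C_1^{-6}d^2.\tag{12}
$$
Note also that (8) forces $d\ge C_1$.

a) We have $\mathbb E\|\Gamma\|\le1+\sqrt{m/n}<30$. Markov's inequality gives the claim.

b) The vectors $g_l'=(g_{2l}-g_{2l-1})/\sqrt2$, $l\le400n$, are independent and distributed like $g_1$. By the triangle inequality,
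$$
\sum_{l\le m}|\langle g_l,v\rangle+z|\ge\sum_{l\le400n}|\langle g_l',v\rangle|=:F(v).
$$
For $|v|=1$ we have $\mathbb EF(v)=400\sqrt{2n/\pi}>300\sqrt n$. Symmetrization with independent random signs $\xi_l$ and the contraction principle give
$$
\mathbb E\sup_{|v|\le1}\big(\mathbb EF(v)-F(v)\big)\le2\,\mathbb E\Big|\sum_l\xi_lg_l'\Big|\le40\sqrt n .
$$
The supremum is nonnegative, so it is at most $200\sqrt n$ with probability at least $4/5$. This proves the claim.

c) Fix $H\in\mathcal H$. If $\kappa(H)=0$, then $\dim\ker H\ge q\ge d$ and there is nothing to prove.

Otherwise write $H=U\Sigma O$, where $U$ is $m\times k$ with orthonormal columns, $O$ is orthogonal, and $\Sigma=\operatorname{diag}(\Sigma_1,\Sigma_2)$. Here $\Sigma_1$ carries the $q$ smallest singular values, so $\|\Sigma_1\|=\kappa(H)$ and $\Sigma_2$ is invertible. Split $\Gamma U=(G_1\ G_2)$ accordingly. Its entries are independent $N(0,1/n)$ variables.

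Condition on $G_2$, and let $Q$ be the orthogonal projection onto the complement of its range. Almost surely this complement has dimension $N=q+d$. In an orthonormal basis of it, $QG_1$ is an $N\times q$ Gaussian matrix. Complete it to a square matrix with $d$ further independent columns.

Since $d\le n/24$, we have $2d\le N/2$. Also $n/8\le N\le n$. By Szarek's estimate, with probability at least $1-Ce^{-cd^2}$, the square matrix has norm at most $Cd/n$ on a subspace of dimension $2d$. Intersecting with $\mathbb R^q$ gives a subspace $E$ of dimension at least $d$ on which $QG_1$ has norm at most $Cd/n$.

The preimage of $E$ under $\Sigma_1$ has dimension at least $d$. For $a_1$ in this preimage, choose $a_2$, linearly in $a_1$, so that
$$
G_2\Sigma_2a_2=-(I-Q)G_1\Sigma_1a_1.
$$
The vectors $a=(a_1,a_2)$ form a subspace of dimension at least $d$, and
$$
|\Gamma HO^\top a|=|QG_1\Sigma_1a_1|\le C\kappa(H)\,\frac dn\,|a| .
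$$
This provides $W$. By (12), the union bound over $\mathcal H$ has total failure probability at most $1/5$ when $C_1$ is large.

d) Fix $\Lambda$ and $H$, and condition on $(g_l)_{l\in\Lambda}$. The matrix $\Gamma H$ depends only on the other columns. So $F=\|Q_\Lambda\Gamma H\|_{\rm HS}$ satisfies
$$
\mathbb EF^2=\frac{n-|\Lambda|}n\|H\|_{\rm HS}^2\ge\frac14\|H\|_{\rm HS}^2 .
$$
As a function of standard Gaussian variables, $F$ is $(6/\sqrt n)$-Lipschitz. The Gaussian Poincaré inequality gives $\mathbb EF\ge\frac12\|H\|_{\rm HS}-6/\sqrt n$. By Gaussian concentration,
$$
\mathbb P\Big(F<\tfrac12\|H\|_{\rm HS}-7\sqrt d\Big)\le e^{-nd/72}.
$$
There are at most $2^{800n}|\mathcal H|$ pairs $(\Lambda,H)$. By (12) and $C_1\le d\le n$, the total failure probability is at most $1/5$ when $C_1$ is large. $\square$
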